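\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Jac}{\operatorname{Jac}}

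\title[Takens' Last Problem and physical measures]{Takens' Last Problem and the non-prevalence of physical measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Surface diffeomorphisms with historic behavior on a set of positive Lebesgue measure are known to be dense in Newhouse domains. Density leaves open whether one more perturbation, chosen at random, removes this behavior. We construct historic behavior that cannot be removed in this way. On every closed connected manifold $M$ of dimension at least two and for every finite $r$, there is a $C^r$ diffeomorphism $F$ such that, for \emph{every} smooth diffeomorphism $\varphi$ near the identity, Lebesgue almost every point of $M$ has historic behavior for $\varphi\circ F$. If $\varphi$ ranges over a prescribed compact set of such diffeomorphisms, then $F$ can be taken of class $C^\infty$. Consequently, the diffeomorphisms without any physical measure do not form a shy (Haar null) subset of the group $\Diff^\infty(M)$. Thus the existence part of Palis' conjecture fails when density is replaced by prevalence in this group, already on surfaces. We also show that historic behavior on a set of positive measure is not shy in any open subset of the absolute Newhouse domain.
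\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold and $\Diff^r(M)$ the group of its $C^r$ diffeomorphisms with the $C^r$ topology. The statistics of the forward orbit of $x\in M$ under $f\in\Diff^r(M)$ are recorded by the empirical measures
\begin{equation}\label{emp}
\delta^n_{x,f}=\frac1n\sum_{t=0}^{n-1}\delta_{f^t(x)}.
\end{equation}
For a $C^2$ Axiom A diffeomorphism they converge, for Lebesgue almost every $x$, to one of finitely many physical measures \cite{Bo}. Palis \cite{Pa} conjectured that the same picture holds for a dense set of systems. When \eqref{emp} does not converge, $x$ is said to have \emph{historic behavior} \cite{Ru}. Takens' Last Problem \cite{Tk} asks for persistent classes of smooth systems in which this happens on a set of positive Lebesgue measure.

For surface diffeomorphisms the known answers are density theorems. Building on Colli and Vargas \cite{CV}, Kiriki and Soma \cite{KS} showed that historic wandering domains occur densely in Newhouse domains for $2\le r<\infty$. Berger and Biebler \cite{BB} treated the smooth and analytic cases. Kiriki, Li, Nakano, Soma and Vargas \cite{KLNSV} found an open set in which the statistics of any orbit of a horseshoe can be realized on a wandering domain after a small perturbation. See \cite{Ba,KNS,ST,Ya} for higher dimensions. Maps for which almost every point is historic have been found in special classes, such as quadratic maps \cite{HK}, certain partially hyperbolic diffeomorphisms \cite{CYZ} and Anosov--Katok diffeomorphisms \cite{Ta}.

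In the density theorems, each example is made by infinitely many perturbations fitted to a given map, and nothing is said about what a further perturbation does. One could therefore still hope that historic behavior has probability zero among surface diffeomorphisms, and that almost every diffeomorphism has a physical measure.

We show that both hopes are false when probability zero is understood in the sense of the group $\Diff^\infty(M)$. We build the diffeomorphism first, and the perturbation is chosen afterwards. Theorem~\ref{thmA} gives a diffeomorphism of any prescribed finite regularity for which almost every point stays historic after composition with any smooth map near the identity. Theorem~\ref{thmB} is the $C^\infty$ counterpart, and it implies that the existence of a physical measure is not prevalent. Theorem~\ref{thmC} places the phenomenon in Newhouse domains.

\section{Basic concepts and main results}

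From now on $d=\dim M\ge2$. This is necessary, since the empirical measures of a circle diffeomorphism converge at every point.

\subsection{Totally historic diffeomorphisms and shy sets}
A probability measure is \emph{physical} for $f$ if it is the weak$^*$ limit of \eqref{emp} for a set of points $x$ of positive Lebesgue measure.

\begin{dfn}
A diffeomorphism is \emph{totally historic} if Lebesgue almost every point of $M$ has historic behavior.
\end{dfn}

A totally historic diffeomorphism has no physical measure.

The group $\Diff^\infty(M)$ is Polish and has no Haar measure. The standard substitute for null sets goes back to Christensen \cite{Ch} and to Hunt, Sauer and Yorke \cite{HSY}; see \cite{EN} for non-abelian groups.

\begin{dfn}
A subset of a Polish group is \emph{shy}, or \emph{Haar null}, if it lies in a Borel set $\mathcal B$ for which some Borel probability measure $\mathbb P$ satisfies $\mathbb P(g\mathcal Bh)=0$ for all $g,h$ in the group. The complement of a shy set is \emph{prevalent}.
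\end{dfn}

\subsection{Persistence under all smooth perturbations}

\begin{mthm}\label{thmA}
For every integer $r\ge1$ there is an integer $s>r$ with the following property. Arbitrarily $C^r$-close to the identity there is $F\in\Diff^r(M)$ such that $\varphi\circ F$ is totally historic for every $\varphi$ in some neighborhood of the identity in $\Diff^s(M)$.
\end{mthm}

Since $\varphi\circ F\circ\psi$ is conjugate to $\psi\circ\varphi\circ F$, one may also perturb on both sides.

\subsection{The $C^\infty$ case}

\begin{mthm}\label{thmB}
For every neighborhood $\cU$ of the identity in $\Diff^\infty(M)$ there is another one, $\cN$, with the following property. For every compact set $\cK\subset\cN$ there is $F\in\cU$ such that $\varphi\circ F$ is totally historic for every $\varphi\in\cK$.
\end{mthm}

The set $\cK$ may be any continuous family with compact parameter space, or an infinite-dimensional set of maps with uniform analytic or Gevrey bounds. For instance, there is a smooth diffeomorphism $F$ of the two-torus such that $x\mapsto F(x)+v$ is totally historic for all small $v\in\R^2$. Talebi \cite{Ta} asked for non-trivial finite-dimensional families with a positive measure set of such non-statistical parameters.

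\begin{cor}\label{cor}
The set of totally historic diffeomorphisms is not shy in $\Diff^\infty(M)$. In particular, the existence of a physical measure is not prevalent, and neither is the almost everywhere convergence of empirical measures.
\end{cor}

This may be compared with Berger's theorem \cite{Be} on generic families with infinitely many sinks for all parameters. That result concerns the finiteness part of Palis' conjecture, whereas Corollary~\ref{cor} concerns the existence part.

\subsection{Newhouse domains}
Let $M$ be a surface. The \emph{absolute Newhouse domain} consists of the diffeomorphisms having a basic set with robust homoclinic tangencies which contains an area-contracting and an area-expanding periodic orbit \cite{Tu}.

\begin{mthm}\label{thmC}
Let $\cU\subset\Diff^\infty(M)$ be a non-empty open subset of the absolute Newhouse domain. The set of $f\in\cU$ for which almost every point of some open disc has historic behavior is not shy.
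\end{mthm}

\subsection{Open problem and outline}
Our theorems do not produce an open subset of $\Diff^r(M)$. In Theorem~\ref{thmA} the perturbations are smoother than $F$, and in Theorem~\ref{thmB} the map $F$ depends on $\cK$. The proof also uses that perturbations act by composition, and we claim nothing about general additive perturbations in charts. In particular, we do not settle the following question.

\begin{problem}
Do the totally historic diffeomorphisms of a surface have non-empty interior in $\Diff^r(M)$ for some $2\le r\le\infty$?
\end{problem}

The idea of the proof is as follows. Suppose that the return map to a ball is the identity up to an unknown small smooth error. We compose it with a slow rotation along a thin tube. The tube is folded and squeezed so that the error displaces orbits sideways by amounts that record its Taylor coefficients. A small deformation of the tube, fixed in advance, then acts differently on differently displaced orbits, and it can be chosen to cancel the effect of the error to any order. After one turn, the return map to a smaller ball is much closer to the identity, and the construction can be repeated. A weak drift carries almost every orbit from each ball to the next. On the way, the orbit spends a very long time in one of two disjoint regions, and these regions alternate.

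The use of successive periodic approximations comes from Anosov and Katok \cite{AK}, and their use for historic behavior from Talebi \cite{Ta}. Cancelling an unknown error to high order by a fixed design is the principle of composite pulses in quantum control \cite{BHC,KLV}. Insensitivity to parameters up to a finite order also underlies \cite{Be}. We use none of the results of these papers.

Section~\ref{sec:tame} fixes the language for derivative estimates. Sections~\ref{sec:comp} to~\ref{sec:ren} prove three lemmas, of which the first contains the cancellation. The theorems are proved in Section~\ref{sec:proofs}.

\section{Tame maps and moderate families}\label{sec:tame}

We write $\B_\rho\subset\R^d$ and $\D_\rho\subset\R^{d-1}$ for the closed balls of radius $\rho$ about the origin, and $X^t$ for the flow of a vector field $X$. Throughout, $\eps>0$ is a small parameter and
\[
\lambda=\log(1/\eps).
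\]
The letters $C,c$ denote positive constants independent of $\eps$, and $\nu$ denotes exponents that depend \emph{only on $d$}. They may change from line to line.

\subsection{Tame maps}
Let $\Lambda\ge1$. A map $\psi$ is \emph{$(\Lambda,l)$-tame} if $\|D^j\psi\|\le\Lambda^j$ for $1\le j\le l$.

\begin{lem}\label{lem:tame}
For every $l$ there is $C_l$ with the following properties.
\begin{enumerate}[\rm(1)]
\item A composition of two $(\Lambda,l)$-tame maps is $(C_l\Lambda^2,l)$-tame.
\item If $\psi$ is $(\Lambda,l)$-tame and $\|D\psi^{-1}\|\le\Lambda$, then $\psi^{-1}$ is $(C_l\Lambda^4,l)$-tame.
\item If $\psi_1,\dots,\psi_N$ are $(\Lambda,l)$-tame and $\|D(\psi_j\circ\dots\circ\psi_i)\|\le2$ for all $i\le j$, then $\psi_N\circ\dots\circ\psi_1$ is $(C_lN\Lambda^2,l)$-tame.
\end{enumerate}
\end{lem}

\begin{proof}
Items (1) and (2) follow from the chain rule. For (3), put $\Psi_j=\psi_j\circ\dots\circ\psi_1$. We show by induction on $l$ that $\|D^l\Psi_j\|\le C(N\Lambda^2)^{l-1}$. The difference $D^l\Psi_{j+1}-D\psi_{j+1}D^l\Psi_j$ is a sum of terms containing $D^q\psi_{j+1}$ with $2\le q\le l$. Each is at most
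$C\Lambda^q(N\Lambda^2)^{l-q}\le CN^{-1}(N\Lambda^2)^{l-1}$.
Later steps multiply such a term by at most $2$, and there are $N$ steps.
\end{proof}

A family of maps depending on $\eps$ is \emph{$\Lambda$-controlled}, where $\Lambda=\Lambda(\eps)$, if for every $l$ it is $(\Lambda^\nu,l)$-tame for all small $\eps$. The point is that $\nu$ does not depend on $l$.

\subsection{Moderate families}
A family of smooth maps depending on $\eps$ is \emph{moderate} if each of its partial derivatives, including that of order zero, is bounded by some power of $\lambda$ for small $\eps$. The domain may depend on $\eps$. For $\eta=\eta(\eps)>0$, the symbol $\cO(\eta)$ stands for $\eta$ times a moderate family. The plain symbol $O(\cdot)$ refers to the supremum norm only.

Moderate families are closed under sums, products and compositions, under taking reciprocals of functions bounded below by a power of $1/\lambda$, and under inverting maps that are $C^1$-close to the identity. Suppose that $dh/d\theta=A(\theta,u)+\cO(\eps)$ on a bounded interval, where $u$ is a parameter and $A$ is moderate and independent of $h$. Then
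\begin{equation}\label{ode}
h(\theta)=h(\theta_0)+\int_{\theta_0}^\theta A+\cO(\eps)
\end{equation}
as a function of $\theta$, $\theta_0$, $h(\theta_0)$ and $u$. To see this, differentiate the equation repeatedly and use Gronwall's inequality; the Lipschitz constant in $h$ is less than $1$.

We shall replace maps close to the identity by flows, as in backward error analysis \cite[Chapter IX]{HLW}.

\begin{lem}\label{lem:log}
Fix $k\ge1$ and let $0<\tau\le\eps$. To a map $\id+\tau U$ one can associate a vector field $Z$, its \emph{modified field}, which is a universal polynomial in $\tau$ and the derivatives of $U$, such that the following hold when $U$ is moderate.
\begin{enumerate}[\rm(1)]
\item $Z=U+\cO(\tau)$ and $Z^\tau=\id+\tau U+\cO(\tau^{k+1})$.
\item If $\id+\tau U=X^\tau$ with $X$ moderate, then $Z=X+\cO(\tau^{k+1})$.
\end{enumerate}
\end{lem}

\begin{proof}
The Taylor series of $(X^\tau-\id)/\tau$ in $\tau$ is $X+\frac\tau2DX\cdot X+\cdots$, and its coefficients are polynomials in the derivatives of $X$. As a formal series of operators in $X$ it has a two-sided inverse of the same form. Truncate the inverse after $\tau^k$ and apply Taylor's formula.
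\end{proof}

\section{Compensation Lemma}\label{sec:comp}

In this section we build a cell through which orbits pass almost unaffected by a polynomial error. The \emph{cell} is $[0,1]\times\D_{10}$, with coordinates $(\theta,h)=(\theta,h_1,\dots,h_{d-1})$. Let $e$ be the unit vector in the direction of $h_1$, and let $I=[1/5,4/5]$. Fix smooth functions as follows.
\begin{itemize}
\item $\zeta(\theta)\ge0$ is supported in $(1/20,1/10)$ and has integral $1$.
\item $\beta(\theta)\in[0,1]$ is supported in $(1/10,9/10)$ and equals $1$ on $I$.
\item $\omega(h)\in[0,1]$ is supported in $\D_9$ and equals $1$ on $\D_8$.
\end{itemize}
Let $\chi:\D_{10}\to[0,1]$ be smooth and independent of $\eps$, and put
\[
\sigma(\theta,h)=1+\lambda\zeta(\theta)\chi(h),\qquad X=\sigma^{-1}\partial_\theta .
\]
The $X$-orbit of $(0,h)$ reaches $(1,h)$ at time $1+\lambda\chi(h)$.

Fix $k\ge1$, and let $\tau=\tau(\eps)\in(0,\eps]$. Let $\cP$ be the space of polynomial vector fields on $\R^d$ of degree less than $k$, with a fixed basis and norm.

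\begin{lem}[Compensation Lemma]\label{lem:comp}
For small $\eps$ there are smooth diffeomorphisms $K$ and $\Phi$ of $\R^d$, supported in the interior of the cell, with the following properties.
\begin{enumerate}[\rm(1)]
\item $K^{\pm1}$ is $\eps^{-1}$-controlled, and $\Phi=\id+\cO(\eps)$ is supported in $I\times\D_6$.
\item For $u\in\cP$ with $|u|\le\eps$, let $Z_u$ be the modified field of
\[
G_u=K^{-1}\circ(\id+\tau\eps^2u)\circ K\circ(\Phi_*X)^\tau
\]
on $[-1,2]\times\D_6$. Then $(G_u-\id)/\tau$ is moderate. Along the orbits of $Z_u$, the coordinate $h$ and the time are moderate functions of $\theta$ and the initial point, and $h$ varies by $o(1)$.
\item For $h\in\D_4$ and $|u|\le\eps$, the $Z_u$-orbit of $(0,h)$ meets $\{\theta=1\}$ at the point $(1,h+O(\eps^k))$, at time $1+\lambda\chi(h)+O(\eps^k)$.
\end{enumerate}
\end{lem}

Note that $K$ and $\Phi$ do not depend on $u$.

\begin{proof}
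\noindent\emph{Step 1. Recording the error.}
Let $\Gamma$ be a diffeomorphism supported in the interior of $I\times\D_{10}$, and let $\mu(\theta)\ge1$ be smooth and equal to $1$ outside $I$. Define $\ell_\theta,L_\theta\in\cP^*$ and a weight $w$ by
\[
\ell_\theta(u)=\bigl\langle (D\Gamma)^{-1}(u\circ\Gamma)(\theta,0),e\bigr\rangle,\qquad
w=\mu\,\eps^{2-2\beta},\qquad
L_\theta=\int_0^\theta w(\theta')\ell_{\theta'}\,d\theta'.
\]
For a multi-index $\alpha$, let $L_\theta^\alpha$ be the corresponding monomial in the coordinates of $L_\theta$.

\begin{clm}\label{clm:geom}
One can choose $\Gamma$ independent of $\eps$, and $\mu$ with each derivative bounded independently of $\eps$, so that $L_1=0$ and
\begin{equation}\label{dual}
\int c_\alpha(\theta)L_\theta^{\alpha'}\,d\theta=
\begin{cases}1&\text{if }\alpha=\alpha',\\0&\text{if }\alpha\ne\alpha',\end{cases}
\qquad |\alpha|,|\alpha'|\le k,
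\end{equation}
for some smooth functions $c_\alpha$ supported in $I$ and independent of $\eps$.
\end{clm}

\begin{proof}[Proof of Claim]
Take $p_1,\dots,p_n\in\cP^*$ such that no non-zero polynomial of degree at most $k$ vanishes at all of them. Divide $I$ into consecutive intervals $I_0,\dots,I_n$.

Fix $j$. For each $u\ne0$ there are an interior point $x$ of $I_j\times\D_{10}$ and a matrix $A$ of positive determinant with $\langle A^{-1}u(x),e\rangle<0$. The unit sphere of $\cP$ is compact, so finitely many pairs $(x,A)$ serve for all $u\neq0$, and the points $x$ may be taken distinct. Since $d\ge2$, there is a diffeomorphism supported in the interior of $I_j\times\D_{10}$ which sends distinct points $(\theta,0)$ to these points $x$ with derivatives $A$. Doing this for every $j$ defines $\Gamma$.

Now no $u\ne0$ satisfies $\ell_\theta(u)\ge0$ for all $\theta$ in the interior of $I_j$. Hence there are finitely many bump functions $\psi\ge0$, supported in the interior of $I_j$, such that the functionals $\int\psi\ell_\theta\,d\theta$ generate $\cP^*$ as a convex cone. Let $\mu-1$ be a non-negative combination of these bumps on $I_j$. Since $w=\mu$ on $I$, the increment of $L$ over $I_j$ can be prescribed arbitrarily, and bounded increments need only bounded coefficients.

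Prescribe the increments so that $L=p_{j+1}$ at the right end of $I_j$ for $j<n$, and so that $L_1=0$. Only the coefficients for $I_0$ and $I_n$ depend on $\eps$. They are bounded because $w\le1$ outside $I$. On $I_1\cup\dots\cup I_{n-1}$ the curve $L$ is independent of $\eps$ and passes through $p_1,\dots,p_n$. So the functions $L^\alpha$ with $|\alpha|\le k$ are linearly independent there, which gives \eqref{dual}.
\end{proof}

Put
\[
E(\theta)=\operatorname{diag}\bigl(\eps^{2\beta}/\mu,\ \eps^{\beta},\dots,\eps^{\beta}\bigr),
\]
a matrix of size $d-1$. Let $S$ be the time-one map of the field $(0,\omega(h)(\log E(\theta))h)$, and put $K=\Gamma\circ S$. The entries of $E$ are at most $1$, so $S(\theta,h)=(\theta,E(\theta)h)$ for $h\in\D_8$. All derivatives of the field are $O(\lambda)$, and its first derivative is at most $\nu\lambda$ for small $\eps$. By Gronwall's inequality, $S^{\pm1}$ and hence $K^{\pm1}$ are $\eps^{-1}$-controlled.

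\medskip
\noindent\emph{Step 2. The equation of motion.}
From now on $u$ is counted among the variables of moderate families. We have $\Gamma^{-1}\circ(\id+\tau\eps^2u)\circ\Gamma=\id+\tau\eps^2\hat u$, where
$\hat u=(D\Gamma)^{-1}(u\circ\Gamma)+\cO(\eps)$.
Write $\hat u=(\hat u^\theta,\hat u^h)$ and evaluate it at $(\theta,E(\theta)h)$. For $h\in\D_7$, the map $K^{-1}\circ(\id+\tau\eps^2u)\circ K$ sends $(\theta,h)$ to $(\theta',h')$ with
\[
\theta'=\theta+\tau\eps^2\hat u^\theta,\qquad
h'=E(\theta')^{-1}E(\theta)\bigl(h+\tau\eps^2E(\theta)^{-1}\hat u^h\bigr).
\]
Since $\log E$ is moderate, $E(\theta')^{-1}E(\theta)$ differs from the identity by $\cO(\tau\eps)$. The first diagonal entry of $\eps^2E^{-1}$ is the moderate function $w$, and the others are $\eps^{2-\beta}=\cO(\eps)$. Also $wE=\cO(\eps)$, so that $w\,\hat u(\theta,Eh)=w\,\hat u(\theta,0)+\cO(\eps)$. Therefore
\[
K^{-1}\circ(\id+\tau\eps^2u)\circ K=\id+\tau\bigl(w\,\ell_\theta(u)e+\cO(\eps)\bigr).
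\]

Let $\Phi=\id+Y$, where $Y=\cO(\eps)$ is supported in $I\times\D_6$. Then $(G_u-\id)/\tau$ is moderate, and Lemma~\ref{lem:log} gives
\begin{equation}\label{Zu}
Z_u=\Phi_*X+w\,\ell_\theta(u)e+\cO(\eps),\qquad
\Phi_*X=X+(\partial_\theta Y)\circ\Phi^{-1}.
\end{equation}
Use $\theta$ as the independent variable. Where $\sigma\ne1$ we have $w=\eps^2$. Hence
\[
\frac{dh}{d\theta}=w\,\ell_\theta(u)e+\cO(\eps),\qquad
\frac{dt}{d\theta}=\sigma+\cO(\eps).
\]
Together with \eqref{ode}, this proves (2) for every such $Y$. The orbit of $(0,h)$ satisfies
\begin{equation}\label{disp}
h(\theta)=h+L_\theta(u)e+\cO(\eps).
\end{equation}
For $h\in\D_4$, define the \emph{defect}
\[
\mathcal E(h,u)=\bigl(t(1)-1-\lambda\chi(h),\ h(1)-h\bigr).
\]
Since $L_1=0$, and $L_\theta=\cO(\eps)$ on the support of $\zeta$, we have $\mathcal E=\cO(\eps)$. For $u=0$ the map $G_u$ is the time-$\tau$ map of $\Phi_*X$, whose orbits cross the cell with no defect. By Lemma~\ref{lem:log}(2),
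\begin{equation}\label{order0}
\mathcal E(h,0)=O(\eps^k).
\end{equation}

\medskip
\noindent\emph{Step 3. Varying $\Phi$.}
Replace $Y$ by $Y+sY'$, where $0\le s\le\eps$ and $Y'$ is moderate and supported in $I\times\D_6$. Write $\partial_\theta Y'=y=(y^\theta,y^h)$. The derivation of \eqref{Zu} remains valid when $s$ is counted among the variables. Differentiate it once in $s$ and then freeze $s$. Uniformly in $s$, we get $\partial_sZ_u=y+\cO(\eps)$.

On the support of $y$ the $\theta$-component of $Z_u$ is $1+\cO(\eps)$. So the variational equations are
\begin{align*}
\frac d{d\theta}\partial_sh&=y^h-w\,\ell_\theta(u)y^\theta e+\cO(\eps)+\cO(\eps)\,\partial_sh,\\
\frac d{d\theta}\partial_st&=-y^\theta+\cO(\eps)+\bigl(\partial_h\sigma+\cO(\eps)\bigr)\partial_sh .
\end{align*}
The support of $\zeta$ lies to the left of $I$, so $\partial_sh=\cO(\eps)$ wherever $\partial_h\sigma\ne0$. Using \eqref{disp}, we obtain $\partial_s\mathcal E=\mathcal Ly+\cO(\eps)$, where
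\[
(\mathcal Ly)(h,u)=\int_I\bigl(-y^\theta,\ y^h-w\,\ell_\theta(u)y^\theta e\bigr)\bigl(\theta,h+L_\theta(u)e\bigr)\,d\theta .
\]
Consequently, for $j\ge1$, replacing $Y$ by $Y+\eps^jY'$ changes $\mathcal E$ by
\begin{equation}\label{change}
\eps^j\mathcal Ly+\cO(\eps^{j+1}).
\end{equation}

\medskip
\noindent\emph{Step 4. Cancelling the defect.}
We show by induction on $j=1,\dots,k+1$ that $Y=\cO(\eps)$ can be chosen so that
\begin{equation}\label{ind}
\partial_u^\alpha\mathcal E(\cdot,0)=\cO(\eps^j)\quad\text{on }\D_4,\qquad 1\le|\alpha|\le k.
\end{equation}
For $j=1$ take $Y=0$. Suppose that \eqref{ind} holds for $j$. We look for $y$ of the form
\[
y(\theta,h)=\sum_{1\le|\alpha|\le k}c_\alpha(\theta)y_\alpha(h),
\]
with $y_\alpha$ moderate and supported in $\D_6$. By \eqref{dual} with $\alpha'=0$, the primitive $Y'=\int_0^\theta y$ is supported in $I\times\D_6$. By \eqref{dual} again,
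\[
\partial_u^\alpha\Big|_{u=0}\int_Iy\bigl(\theta,h+L_\theta(u)e\bigr)\,d\theta=\partial_{h_1}^{|\alpha|}y_\alpha(h).
\]
The right-hand side can be made equal on $\D_4$ to any given moderate family. Indeed, extend the family to $\R^{d-1}$ by a continuous linear extension operator for smooth functions \cite{Se}, integrate $|\alpha|$ times in $h_1$, and multiply by a fixed cutoff equal to $1$ on $\D_5$.

Choosing first $y^\theta$ and then $y^h$ in this way, we solve
\[
\partial_u^\alpha(\mathcal Ly)(\cdot,0)=-\eps^{-j}\partial_u^\alpha\mathcal E(\cdot,0),\qquad1\le|\alpha|\le k.
\]
By \eqref{change}, $Y+\eps^jY'$ satisfies \eqref{ind} for $j+1$.

Finally take $j=k+1$ and expand $\mathcal E$ in $u$ to order $k$. Since $\mathcal E$ is moderate and $|u|\le\eps$, the estimates \eqref{order0} and \eqref{ind} give $\mathcal E=O(\eps^k)$. This is (3).
\end{proof}

\section{Funnel Lemma}\label{sec:funnel}

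The next lemma controls the drift from one ball to the next. A \emph{run} of a sequence in a set $R$ is a finite or infinite block of consecutive terms lying in $R$.

\begin{lem}[Funnel Lemma]\label{lem:funnel}
Let $W$ be a smooth vector field and $V$ a smooth function near a compact subset $\Sigma$ of a manifold. Suppose that $dV(W)<0$ on $\Sigma$, except at finitely many interior points which are hyperbolic zeros of $W$ and are not sinks. Then these zeros have small neighborhoods $R$, and there are $c,C>0$, such that the following hold for all small $\gamma>0$.
\begin{enumerate}[\rm(1)]
\item A finite or infinite sequence $(z_j)$ in $\Sigma$ with $\operatorname{dist}(z_{j+1},W^\gamma(z_j))\le c\gamma$ consists of at most one run in each $R$ and at most $C/\gamma$ other terms.
\item If $G_1,G_2,\dots$ are $c\gamma$-close to $W^\gamma$ in $C^1$ on $R$, then the set of $z\in R$ with $G_j\circ\dots\circ G_1(z)\in R$ for all $j<L$ has volume at most $C\exp(-c\gamma L)$.
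\end{enumerate}
\end{lem}

\begin{proof}
For (2), take coordinates $(z_{\rm u},z_{\rm s})$ at the zero in which $DW$ is block diagonal, with $\langle DWv,v\rangle$ positive definite on the first factor and negative definite on the second. Let $R$ be a small ball, and let $c$ be small. While two orbits stay in $R$, a difference $v$ with $|v_{\rm s}|\le|v_{\rm u}|$ keeps this property, and $|v_{\rm u}|$ grows by a factor at least $1+2c\gamma$ at each step. So the set in question meets each slice $\{z_{\rm s}=\text{const}\}$ in a set of diameter at most $C\exp(-c\gamma L)$. Now apply Fubini's theorem.

For (1), let $n$ be the number of zeros, and let $R'\subset R$ be the concentric ball of half the radius. Steps have length $O(\gamma)$, and a step from $R\setminus R'$ lowers $V$ by a fixed multiple of $\gamma$. So the steps of a crossing of $R\setminus R'$ lower $V$ in total by at least some $D>0$. Choose neighborhoods $R''\subset R'$ of the zeros on which $V$ oscillates by less than $D/(4n)$. Decrease $c$ so that every step from a point outside the sets $R''$ lowers $V$ by at least $c\gamma$.

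Along any segment of the sequence, the net increase of $V$ is at most $D/3$. Indeed, on entering some $R''$, skip to the last visit to that set in the segment; this happens at most $n$ times. Hence a sequence that visits $R''$ and then leaves $R$ never returns to $R''$. So the visits to each $R''$ lie in a single run in $R$. Every step outside these runs lowers $V$ by $c\gamma$, and $V$ is bounded on $\Sigma$.
\end{proof}

\section{Renormalization Lemma}\label{sec:ren}

We now carry out one step of the construction, in coordinates $z=(z_1,\dots,z_d)$ on $\B_3$. Put
\[
\Delta_0=\{z\in\B_3:z_2\le-1/2\},\qquad \Delta_1=\{z\in\B_3:z_2\ge1/2\}.
\]

\begin{dfn}
Let $0<\eps,\delta\le1/10$. A $C^1$ map $g:\B_3\to\R^d$ is an \emph{$(\eps,\delta)$-return map} if
\begin{itemize}
\item $|g(z)-z|\le\delta$ on $\B_2$, and $|g(z)-z|\le1/10$ on $\B_3$;
\item $|g(z)|\le|z|+\delta$ on $\B_3$, and $|g(z)|\le|z|-\eps$ when $|z|\ge5/2$.
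\end{itemize}
\end{dfn}

Such a map sends $\B_3$ into its interior. Its image contains $\B_2$, by Brouwer's theorem applied to $z\mapsto y+z-g(z)$ for $y\in\B_2$.

\begin{lem}[Renormalization Lemma]\label{lem:ren}
Let $r\ge1$, let $a\ge12$ be sufficiently large in terms of $r$ and $d$, and let $A\ge1$. Write
\[
\gamma=\gamma_{(1)}=\eps^a,\qquad\gamma_{(2)}=\gamma^3.
\]
There is $k\ge r+1$ such that for all small $\eps$ and each $i\in\{0,1\}$ there are
\begin{itemize}
\item a smooth diffeomorphism $P$ supported in the interior of $\B_3$, which satisfies $\|P-\id\|_{C^r}\le\eps^{2r+3}$,
\item a smooth embedding $\kappa:\B_3\to\B_2$, an integer $N\le1/\gamma$ and sets $R_1,R_2\subset\B_3$,
\end{itemize}
with the following properties. Let $g$ be any $(\eps,\gamma^{10})$-return map which is $(1/\eps,k)$-tame on $\B_2$, and put $G=g\circ P$.
\begin{enumerate}[\rm(1)]
\item $G^j(\kappa\B_3)$ is disjoint from $\kappa\B_3$ for $0<j<N$, and $g^+=\kappa^{-1}\circ G^N\circ\kappa$ is a well-defined $(\gamma^{20},\eps^A)$-return map.
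\item The maps $P\circ G^j\circ\kappa$, $0\le j<N$, have Jacobian at most $1/\gamma$, and their images lie in one set of volume at most $\eps^{3/2}$. For $i'\in\{0,1\}$ and $z\in\Delta_{i'}$, a proportion at least $1-4/\lambda$ of these maps send $z$ into $\Delta_{i'}$.
\item For each $l$, the following holds when $\eps$ is small in terms of $l$. The maps $\kappa^{\pm1}$ are $(1/\gamma,l)$-tame, and if $g$ is $(\Lambda,l)$-tame on $\B_2$ with $\Lambda\ge1/\gamma$, then $g^+$ is $(\Lambda^{10},l)$-tame on $\B_2$.
\item The $G$-orbit of any $z\in\B_3$, stopped when it enters $\kappa\B_3$, splits into three consecutive, possibly empty parts. The first consists of at most one run in $R_1$ and at most $1/(\eps\gamma_{(1)})$ other points. The second and third together consist of at most one run in $R_2$, lying in the third, and at most $1/(\eps\gamma_{(2)})$ other points. If $|z|\ge2$ and the first part is finite, then the second has at least $\eps/\gamma^3$ points, and $P$ sends a proportion at least $1-5/\lambda$ of them into $\Delta_i$.
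\item For $q\in\{1,2\}$ and $t\ge1$, the set of points whose orbit begins with a run in $R_q$ of length at least $t/(\eps\gamma_{(q)})$ has volume at most $\exp(-t/\sqrt\eps)$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose an exponent $b$ in terms of $r$ and $d$, then $a$, then $k$, and finally take $\eps$ small. All estimates are uniform in $g$.

\medskip
\noindent\emph{Step 1. The rotation.}
Let $m=8\lceil\eps^{-2}\rceil$. Near the unit circle of the $(z_1,z_2)$-plane we use the coordinates $(\theta,h)\in(\R/m\Z)\times\R^{d-1}$ given by
\[
\Pi(\theta,h)=\Bigl(\bigl(1+\tfrac{h_1}m\bigr)\cos\tfrac{2\pi\theta}m,\ \bigl(1+\tfrac{h_1}m\bigr)\sin\tfrac{2\pi\theta}m,\ \tfrac{h_2}m,\dots,\tfrac{h_{d-1}}m\Bigr).
\]
The distance to the circle is $|h|/m$. The \emph{tube} $\{|h|\le10\}$ has volume $O(\eps^2)$ and consists of $m$ cells $[n,n+1]\times\D_{10}$.

Fix a smooth $\chi:\D_{10}\to[0,1]$ with $\chi=i$ for $|h|\ge3/4$, and such that on $\D_{1/2}$ we have $\chi=0$ for $h_1\le-1/48$ and $\chi=1$ for $h_1\ge1/48$. The cells in $m/8\le\theta\le3m/8$ have \emph{type $1$}. They lie in $\Delta_1$, and we give them the function $\chi_1=\chi$. The cells in $5m/8\le\theta\le7m/8$ have \emph{type $0$}. They lie in $\Delta_0$ and get the function $\chi_0=1-\chi$. The other cells get the zero function. As in Section~\ref{sec:comp}, this defines $\sigma$ and $X$ on the tube. Every orbit of $X$ is periodic, with the same period $T=m+\lambda m/4$. Put
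\[
N=\lceil\eps^{-b}\rceil,\qquad\tau=T/N,\qquad
\xi=\frac1\tau\int_0^\theta\sigma(\theta',h)\,d\theta'\in\R/N\Z .
\]
Then $\eps^b\le\tau\le\eps^{b-3}$. In the coordinates $(\xi,h)$, the map $p_0=(\omega X)^\tau$ is $(\xi,h)\mapsto(\xi+\omega(h),h)$. Extend it by the identity outside the tube.

Apply Lemma~\ref{lem:comp} in each cell, with the integer $k$ still to be chosen. We get diffeomorphisms $K$ and $\Phi$ of the tube. Regard $H=K\circ\Phi$ as a diffeomorphism of $\B_3$. It preserves each cell, and it is the identity outside the tube and where $\theta$ is within $1/20$ of an integer. Put $p=H\circ p_0\circ H^{-1}$, and let $\kappa(z)$ be the point with $(\xi,h)=z/12$. Note that $H=\id$ near $\kappa\B_3$.

By Lemmas~\ref{lem:tame} and~\ref{lem:comp}, $H^{\pm1}$ is $\eps^{-1}$-controlled in the coordinates $z$, and the changes of coordinates between $z$, $(\theta,h)$ and $(\xi,h)$ are $N$-controlled. The exponents do not depend on $k$. The field $H_*(\omega X)$ has $C^{r+1}$ norm at most $\eps^{-\nu(r+2)}$. So we can fix $b\geq4$, depending only on $r$ and $d$, such that $\|p-\id\|_{C^r}\le\eps^{2r+4}$.

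\medskip
\noindent\emph{Step 2. The drift.}
Let $v$ be a smooth even function with $v(\rho)=(\rho-1)^2$ for $\rho\ge1/2$, with $-2\le v'<0$ on $(0,1)$, and with $v''(0)<0$. Put
\[
V(z)=v\bigl(|(z_1,z_2)|\bigr)+z_3^2+\dots+z_d^2.
\]
Within distance $1/2$ of the circle, $V$ is the squared distance to it, and $-\nabla V=(0,-2h)$ in the coordinates $(\theta,h)$. The only critical point off the circle is the origin, which is non-degenerate and not a minimum. Also $\langle z,\nabla V\rangle>0$ for $|z|\ge3/2$.

Let $v_1$ be a smooth $1$-periodic function which equals $\xi^2$ for $|\xi|\le1/3$ and whose only other critical point modulo $1$ is a non-degenerate maximum at $1/2$. Put
\[
V_1(\xi,h)=v_1(\xi)+|h|^2,\qquad
W_1=-\varpi(V_1)\,\bigl(\omega_1(h)v_1'(\xi),\,2h\bigr).
\]
Here $\omega_1\ge0$ is smooth, equals $1$ on $\D_{1/2}$ and vanishes outside $\D_1$. The smooth function $\varpi\ge0$ vanishes exactly on $[0,(2.1/12)^2]$ and equals $1$ on $[1/9,\infty)$. Within distance $1/3$ of a point $(j,0)$ with $j\in\Z$, the field $W_1$ is zero or points straight at $(j,0)$.

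Define a smooth field $W$ on $\B_3$ as follows.
\begin{itemize}
\item For $|h|\le3$, let $W=\gamma^3W_1$ in the coordinates $(\xi,h)$.
\item For $3\le|h|\le7/2$, let $W=(0,-2\varrho h)$, where $\varrho$ passes from $\gamma^3$ to $\gamma$ by means of a fixed cutoff function of $|h|$.
\item Elsewhere, let $W$ be $-\gamma\nabla V$ times a fixed cutoff which equals $1$ on $\B_{2.7}$ and vanishes near $\partial\B_3$.
\end{itemize}
These definitions match because $\xi$ depends only on $\theta$ for $|h|\ge3/4$. Finally put
\[
P=H\circ p_0\circ W^1\circ H^{-1},
\]
where $W^1$ is the time-one map. The $C^{r+1}$ norm of $H_*W$ is at most $\gamma N^{\nu(r+2)}$. We require $a$ to be so large that
\begin{equation}\label{gamma}
\gamma N^{\nu(r+2)}\le\eps^{2r+4}
\end{equation}
for each of the finitely many exponents $\nu$ in this proof. Then $\|P-\id\|_{C^r}\le\eps^{2r+3}$.

Let $\tilde g=H^{-1}\circ g\circ H$. We shall study
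\[
\tilde G=H^{-1}\circ G\circ H=G_0\circ W^1,\qquad\text{where }G_0=\tilde g\circ p_0 .
\]
Interpolation between the $C^0$ and $C^2$ norms gives $\|g-\id\|_{C^1(\B_2)}\le C\gamma^5/\eps$. By \eqref{gamma}, $\tilde g$ is therefore $\gamma^4$-close to the identity in $C^1$, both in the coordinates $z$ on $\B_2$ and in the coordinates $(\xi,h)$ on $\{|h|\le5\}$. So for $|h|\le3$,
\begin{equation}\label{rough}
G_0(y)=y+(1,0)+O(\gamma^4),\qquad
\tilde G(y)=W_1^{\gamma^3}(y)+(1,0)+O(\gamma^4),
\end{equation}
where $y=(\xi,h)$ and the errors are $O(\gamma^4)$ in $C^1$.

\medskip
\noindent\emph{Step 3. Cancellation along the tube.}
We claim that, if $k$ is large enough, then
\begin{equation}\label{ring}
|\kappa^{-1}\circ G_0^N\circ\kappa(z)-z|\le\eps^A\qquad(z\in\B_3).
\end{equation}
In this step we use the coordinates $(\theta,h)$ with $\theta$ lifted to $\R$. We write $\approx$ for equality up to $O(\eps^{k-b'})$, where $b'$ depends on $b$ and $d$ but not on $k$.

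The map $\Pi$ is a fixed smooth chart composed with division by $m$. So in these coordinates $\|D^kg\|\le Cm(\eps m)^{-k}\le C\eps^{k-2}$ and $|g-\id|\le Cm\gamma^{10}$. Write the Taylor polynomial of degree $k-1$ of $g-\id$ at $(n,0)$ as $\tau\eps^2u_n$. Then
\[
g\approx\id+\tau\eps^2u_n\quad\text{on }[n-1,n+2]\times\D_{10}.
\]
All norms on $\cP$ are equivalent. Hence, in coordinates centered at $(n,0)$, we have $|u_n|\le\eps$ for large $k$, and $u_n\approx u_{n+1}$ coefficientwise.

Let $Z_n$ be the field of Lemma~\ref{lem:comp} for the $n$th cell and the polynomial $u_n$. We use it on the enlarged cell $n-1/40\le\theta\le n+1+1/40$. There, by Lemma~\ref{lem:log}, the map
\[
\hat G=\Phi\circ G_0\circ\Phi^{-1}=K^{-1}\circ g\circ K\circ(\Phi_*X)^\tau
\]
satisfies $\hat G\approx Z_n^\tau$ for $|h|\le2$. On the overlap of two enlarged cells we have $K=\Phi=\id$ and $X=\partial_\theta$. There $Z_n$ and $Z_{n+1}$ are given by the same polynomial expression in $u_n$ and $u_{n+1}$ respectively, so $Z_n\approx Z_{n+1}$.

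For a point $y$ of the $n$th enlarged cell with $|h|\le1$, write $y=Z_n^t(n,h_0)$ and put
\[
\Omega_n(y)=\Bigl(t+\int_0^n\sigma(\theta,h_0)\,d\theta,\ h_0\Bigr).
\]
By Lemma~\ref{lem:comp}(2), $\Omega_n$ has Lipschitz constant at most $\eps^{-3}$. Therefore
\[
\Omega_n(\hat G(y))\approx\Omega_n(y)+(\tau,0).
\]
By Lemma~\ref{lem:comp}(3) and $Z_n\approx Z_{n+1}$, we also have $\Omega_{n+1}\approx\Omega_n$ on the overlap.

Let $y\in\kappa\B_3$. By \eqref{rough}, its first $N$ iterates under $\hat G$ stay in $\{|h|\le1/2\}$ and pass through the $m$ cells in order, and the last one has $|\theta-m|\le\tau$. Adding up $N$ steps and $m$ changes of cell, we get
\[
\Omega_m(\hat G^N(y))\approx\Omega_0(y)+(T,0)=\Omega_m\bigl(y+(m,0)\bigr).
\]
Near $\theta=m$ the map $\Omega_m$ is $C^1$-close to a translation. Hence $G_0^N(y)=\hat G^N(y)\approx y+(m,0)$. Passing to the chart $\kappa$ multiplies the error by at most $12/\tau$. So \eqref{ring} holds for large $k$, which we now fix.

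\medskip
\noindent\emph{Step 4. Proof of \textup{(1)--(3)}.}
Use the coordinates $y=(\xi,h)$, in which $\kappa\B_3=\{|y|\le1/4\}$. By \eqref{rough}, for $j\le N$ both $\tilde G^j$ and $G_0^j$ are $CN\gamma^3$-close in $C^1$, near this ball, to the translation by $(j,0)$. This gives the disjointness in (1) and the bound $|g^+-\id|\le1/10$. If $|z|\ge5/2$, each step reduces the distance to the moving center $(j,0)$ by at least $c\gamma^3$. So $|g^+(z)|\le|z|-\gamma^{20}$. If $|z|\le2$, the orbit stays where $W_1=0$. So $\tilde G^N=G_0^N$ on $\kappa\B_2$, and $|g^+(z)-z|\le\eps^A$ by \eqref{ring}.

For the remaining inequality in (1), put $\rho_j(y)=|G_0^{-j}(y)|$ for $|y-(j,0)|\le0.3$. Wherever $W_1\ne0$, the gradient of $\rho_j$ is close to the unit vector pointing away from $(j,0)$. So $W^1$ does not increase $\rho_j$. Also $\rho_{j+1}\circ G_0=\rho_j$. Hence $\rho_N(\tilde G^N(y))\le|y|$, that is, $\tilde G^N(y)=G_0^N(y')$ for some $y'$ with $|y'|\le|y|$. By \eqref{ring}, $|g^+(z)|\le|z|+\eps^A$. This proves (1).

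The images in (2) lie in the tube, and the Jacobians are at most $N^\nu\le1/\gamma$. In a region of $h$ where $\chi_{i'}\equiv1$, the cells of type $i'$ occupy a fixed interval of $\xi$ of length
\[
\frac{(1+\lambda)m}{4\tau}=\frac{1+\lambda}{4+\lambda}N\ge\Bigl(1-\frac3\lambda\Bigr)N.
\]
Each step increases $\xi$ by $1+O(\gamma)$, and $H$ preserves cells. So we have the following.
\begin{itemize}
\item[$(*)$] Suppose that $N$ consecutive points of a $\tilde G$-orbit in $\{|h|\le4\}$ stay at a fixed positive distance from $\{\chi_{i'}\ne1\}$. Then $P$ sends at least $(1-4/\lambda)N$ of the corresponding points of the $G$-orbit into $\Delta_{i'}$.
\end{itemize}
This applies to the orbit of $\kappa(z)$ for $z\in\Delta_{i'}$, since $h_1=z_2/12$. This proves (2).

The map $\kappa^{\pm1}$ is $N$-controlled. On the orbits starting in $\kappa\B_2$, each step is a translation followed by $g$ conjugated by an $N$-controlled change of coordinates. By Lemma~\ref{lem:tame}(1), each step is $(C\Lambda^4,l)$-tame. By Lemma~\ref{lem:tame}(3) and \eqref{rough}, the composition of the $N$ steps is $(CN\Lambda^8,l)$-tame. This proves (3).

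\medskip
\noindent\emph{Step 5. Proof of \textup{(4)} and \textup{(5)}.}
We follow an orbit of $\tilde G$. For $1.6\le|z|\le3$, each step lowers $|z|$ by at least $c\gamma$. This is due to $W$ on $\B_{2.6}$ and to $g$ outside it. So after at most $C/\gamma$ steps the orbit is in $\B_{1.8}$, and it stays there. If it starts with $|z|\ge2$, it arrives in $\B_{1.8}$ with $|z|\ge1.6$, far from the tube.

Apply Lemma~\ref{lem:funnel} to $-\nabla V$ on the part of $\B_{1.8}$ at distance at least $1/4$ from the circle, and let $R_1$ be the resulting neighborhood of the origin. Apart from one run in $R_1$, the orbit comes within distance $1/4$ of the circle in $C/\gamma$ steps. From then on, each step multiplies $|h|$ by at most $1-\gamma$ until $|h|\le4$. This takes at most $C\lambda/\gamma$ steps and ends the first part.

The second part consists of the points with $1<|h|\le4$. Each step lowers $|h|$ by at least $\gamma^3$ and at most $C\gamma$, and by at most $C\gamma^3$ once $|h|\le3$. So this part has at most $3/\gamma^3$ points, and at least $c/\gamma^3$ points if the orbit comes from $|z|\ge2$. Here $\chi_i=1$. Since $c/\gamma^3$ is much larger than $N\lambda$, $(*)$ gives the stated proportion.

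In the third part $|h|\le1$. By \eqref{rough}, the orbit taken modulo $1$ in $\xi$ is an $O(\gamma^4)$-pseudo-orbit of $W_1^{\gamma^3}$. Apply Lemma~\ref{lem:funnel} to $W_1$ and $V_1$, with time step $\gamma^3$, on
\[
\{(\xi,h)\in(\R/\Z)\times\D_1: V_1\ge(2.8/12)^2\}.
\]
The only zero is the saddle $(1/2,0)$. Let $R_2$ be the $H$-image of the $N$ lifts of its neighborhood. Apart from one run near these lifts, the orbit comes within distance $2.8/12$ of some $(j,0)$ in $C/\gamma^3$ steps. It enters $\kappa\B_3$ within $N$ further steps. This proves (4).

Finally apply Lemma~\ref{lem:funnel}(2) at the origin, and at each of the $N$ lifts of the saddle to the maps $y\mapsto\tilde G(y+(j,0))-(j+1,0)$. The volume in (5) is at most $N^\nu\exp(-ct/\eps)$, which is less than $\exp(-t/\sqrt\eps)$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

We say that $F_0\in\Diff^\infty(M)$ has an \emph{attracting spot} $D_0=\iota_0(\B_3)$ of period $Q_0$ if $\iota_0$ is a smooth embedding, $F_0^t(D_0)\cap D_0=\emptyset$ for $0<t<Q_0$, and $g=\iota_0^{-1}\circ F_0^{Q_0}\circ\iota_0$ is defined on $\B_3$ and satisfies
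\[
g=\id\text{ on }\B_2,\qquad|g(z)-z|<\tfrac1{10},\qquad|g(z)|\le|z|,
\]
with strict inequality in the last condition for $|z|\ge5/2$. All three theorems follow from the next result.

\begin{prop}\label{prop:main}
For every $r\ge1$ there is $s>r$ with the following property. Let $F_0$ have an attracting spot $D_0$, and let $\cU$ be a neighborhood of $F_0$ in $\Diff^r(M)$. Then there is a neighborhood $\cN$ of the identity in $\Diff^s(M)$ such that:
\begin{enumerate}[\rm(1)]
\item There is $F\in\cU$, equal to $F_0$ outside $D_0$, such that for every $\varphi\in\cN$ almost every point of $D_0$ has historic behavior for $\varphi\circ F$.
\item If $\cK\subset\cN$ is a compact subset of $\Diff^\infty(M)$, there is a $C^\infty$ diffeomorphism $F\in\cU$ with the same properties for every $\varphi\in\cK$.
\end{enumerate}
\end{prop}

\begin{proof}
Call $\varphi$ \emph{admissible} if it lies in $\cN$ in case (1), or in $\cK$ in case (2). Derivatives of maps to or from $D_0$ are measured in the chart $\iota_0$.

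For each $r'\ge1$ choose $a(r')$ as in Lemma~\ref{lem:ren}, non-decreasing in $r'$. Apply that lemma with $A=200\,a(r')a(r'+1)$ to get $k(r')$. Choose $\eps_*(r')>0$ so small that, for $\eps\le\eps_*(r')$, the lemma holds, including (3) with $l=k(r')$, and the constants below that depend only on $r'$ and $k(r')$ are less than $1/\eps$. Put $r_0=r+1$ and $s=k(r_0)$.

\medskip
\noindent\emph{Step 1. The induction.}
We construct numbers $\eps_n$, $r_n$, $Q_n$, smooth diffeomorphisms $F_n$ and balls $D_n=\iota_n(\B_3)$, none of which depends on $\varphi$. Write
\[
\gamma_n=\eps_n^{a(r_n)},\quad\lambda_n=\log(1/\eps_n),\quad f_n=\varphi\circ F_n,\quad g_n=\iota_n^{-1}\circ f_n^{Q_n}\circ\iota_n .
\]
Let $\Lambda_n(l)$ be the least $\Lambda\ge1/\eps_n$ such that $\iota_n^{\pm1}$ and $g_n|_{\B_2}$ are $(\Lambda,l)$-tame for all admissible $\varphi$. Say that level $n$ is \emph{$r'$-ready} if $\eps_n\le\eps_*(r')$ and $\Lambda_n(k(r'))=1/\eps_n$.

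The sets $\bigcup_{t=1}^{Q_0}F_0^t(\iota_0\Delta_i)$, $i=0,1$, are disjoint. Fix disjoint compact neighborhoods $U_0,U_1$ of them. We require the following for every admissible $\varphi$.
\begin{enumerate}[(a)]
\item $f_n^t(D_n)\cap D_n=\emptyset$ for $0<t<Q_n$, and $g_n$ is an $(\eps_n,\gamma_n^{10})$-return map.
\item $Q_n\le1/\eps_n$ and $\sum_{t=1}^{Q_n}\Jac(f_n^t\circ\iota_n)\le1/\eps_n$ on $\B_3$.
\item For $i\in\{0,1\}$ and $z\in\Delta_i$, the proportion of $t\in\{1,\dots,Q_n\}$ with $f_n^t(\iota_n(z))\in U_i$ is at least $1-\sum_{j<n}4/\lambda_j$.
\item Level $n$ is $r_n$-ready.
\end{enumerate}
For $n=0$ these hold if we take $\eps_0$ small and then $\cN$ small. Neither choice depends on $\cK$.

Given level $n$, take $P_n$, $\kappa_n$, $N_n$ from Lemma~\ref{lem:ren} for the order $r_n$, the parameter $\eps_n$ and the index $i_n=n\bmod2$. Let $\hat P_n=\iota_n\circ P_n\circ\iota_n^{-1}$, extended by the identity, and put
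\[
F_{n+1}=F_n\circ\hat P_n,\quad\iota_{n+1}=\iota_n\circ\kappa_n,\quad Q_{n+1}=N_nQ_n,\quad\eps_{n+1}=\gamma_n^{20}.
\]
In case (2), put $r_{n+1}=r_n+1$ if level $n+1$ is $(r_n+1)$-ready. Otherwise, and always in case (1), put $r_{n+1}=r_n$.

The return map of $f_{n+1}$ to $D_n$ is $G_n=g_n\circ P_n$ in the chart $\iota_n$. So $g_{n+1}=g_n^+$. Our choice of $A$ gives $\eps_n^A\le\gamma_{n+1}^{10}$, and (a) follows from Lemma~\ref{lem:ren}(1). For $0\le j<N_n$ and $1\le t\le Q_n$ we have
\begin{equation}\label{tower}
f_{n+1}^{jQ_n+t}\circ\iota_{n+1}=f_n^t\circ\iota_n\circ P_n\circ G_n^j\circ\kappa_n .
\end{equation}
So (b) and (c) follow from Lemma~\ref{lem:ren}(2). By Lemmas~\ref{lem:ren}(3) and~\ref{lem:tame}(1),
\begin{equation}\label{Lam}
\Lambda_{n+1}(l)\le\max\{\Lambda_n(l)^{10},\,1/\eps_{n+1}\}
\end{equation}
whenever $\eps_n$ is small in terms of $r_n$ and $l$. Taking $l=k(r_n)$ shows that level $n+1$ is $r_n$-ready, which gives (d).

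Since $\lambda_{n+1}\ge20\lambda_n$, we may assume that $\eps_0$ is so small that $\sum_n9/\lambda_n<1/10$.

\medskip
\noindent\emph{Step 2. The limit.}
In case (2) we claim that $r_n\to\infty$. Otherwise $r_n$ is eventually equal to some $r'$. Put $l=k(r'+1)$ and $x_n=\lambda_n^{-1}\log\Lambda_n(l)$. These numbers are finite because $\cK$ is compact. By \eqref{Lam}, $x_{n+1}\le\max\{x_n/2,1\}$ for large $n$. So eventually $x_n=1$ and level $n$ is $(r'+1)$-ready, a contradiction.

The maps $\iota_n^{\pm1}$ are $(1/\eps_n,r_n+1)$-tame. Hence
\[
\|\hat P_n-\id\|_{C^{r_n}}\le C\eps_n^{-2r_n-1}\|P_n-\id\|_{C^{r_n}}\le\eps_n .
\]
If $r_n\ge l+1$, composing a map on the right with $\hat P_n$ multiplies its $C^{l+1}$ norm by at most $1+C_l\eps_n$, and moves it in $C^l$ by at most $C_l\eps_n$ times that norm. So $F_n$ converges to a map $F$, in $C^r$ in case (1) and in $C^\infty$ in case (2). The $C^r$ distance from $F$ to $F_0$ is $O(\eps_0)$. For small $\eps_0$, $F$ is a diffeomorphism in $\cU$.

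From now on fix an admissible $\varphi$ and put $f=\varphi\circ F$. For each $n$, $f$ is the composition of $f_n$ on the right with a diffeomorphism supported in $D_n$. So $f^t(D_n)=f_n^t(D_n)$ for $1\le t\le Q_n$. Moreover, an $f$-orbit in $D_n$ returns to $D_n$ every $Q_n$ steps, and these returns follow $G_n$ until the orbit enters $D_{n+1}$.

\medskip
\noindent\emph{Step 3. Where orbits enter $D_n$.}
The sets $T_n=\bigcup_{t\ge1}f^t(D_n)=\bigcup_{t=1}^{Q_n}f_n^t(D_n)$ decrease with $n$. By \eqref{tower}, (b) and Lemma~\ref{lem:ren}(2), $T_{n+1}$ has volume at most $\eps_n^{1/2}$. So almost every $x$ lies outside $T_n$ for all large $n$.

Let $t_n=t_n(x)\ge0$ be the first time at which $f^{t_n}(x)\in D_n$. By Lemma~\ref{lem:ren}(4), an orbit that enters $D_n$ but not $D_{n+1}$ ends with an infinite run. By Lemma~\ref{lem:ren}(5), such orbits form a null set. So all $t_n$ are finite for almost every $x\in D_0$.

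If $x\notin T_n$, then
\begin{equation}\label{entry}
f^{t_n}(x)\notin\iota_n(\B_2).
\end{equation}
Indeed, otherwise $f^{t_n}(x)=f^{Q_n}(y)$ for some $y\in D_n$, because $g_n(\B_3)\supset\B_2$. If $t_n\ge Q_n$, this contradicts the minimality of $t_n$. If $t_n<Q_n$, it gives $x\in T_n$.

\medskip
\noindent\emph{Step 4. When orbits enter $D_n$.}
Write $\eps=\eps_n$ and $\gamma=\gamma_n$. Say that $x$ is \emph{$n$-delayed} if, for some $t\ge0$ and $q\in\{1,2\}$, the point $f^t(x)$ lies in $D_n$ and its $G_n$-orbit begins with a run in $R_q$ of length at least $(t+1)/(\eps\gamma_{(q)})$. Let $J\ge1$ bound the Jacobian of $f^{-1}$. By Lemma~\ref{lem:ren}(5), the set of $n$-delayed points has volume at most
\[
C\eps^{-d}\sum_{t\ge0}J^t\exp\bigl(-(t+1)/\sqrt\eps\bigr),
\]
which is less than $\eps$ for large $n$. By the Borel--Cantelli lemma, almost every $x$ is $n$-delayed for only finitely many $n$.

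Fix $x\in D_0$ with this property and those of Step 3, and let $n$ be large. Between the times $t_n$ and $t_{n+1}$, the returns of $x$ to $D_n$ split into the three parts of Lemma~\ref{lem:ren}(4). Let $t_n'$ and $t_n''$ be the times at which the first and second parts end. Recall that $Q_n\le1/\eps$. A run in $R_1$ begins at a time $t$ with $t+1\le2(t_n+1)\eps^{-2}\gamma^{-1}$, and it takes at most $(t+1)\eps^{-2}\gamma^{-1}$ iterates of $f$. Arguing in the same way for $R_2$, we get
\[
t_n'+1\le4(t_n+1)\eps^{-4}\gamma^{-2},\qquad
t_{n+1}+1\le4(t_n'+1)\eps^{-4}\gamma^{-6}.
\]
Since $\gamma\le\eps^{12}$, this gives $t_{n+1}+1\le(t_n+1)\gamma^{-9}$. Since $\eps_{n+1}=\gamma^{20}$, it follows that $(t_{n+1}+1)\eps_{n+1}\le\frac12(t_n+1)\eps_n$. So for large $n$ we have $t_n+1\le1/\eps_n$, and
\begin{equation}\label{short}
t_n'\le4\eps_n^{-5}\gamma_n^{-2}.
\end{equation}

\medskip
\noindent\emph{Step 5. Historic behavior.}
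By \eqref{entry} and Lemma~\ref{lem:ren}(4), $t_n''-t_n'\ge\eps_n\gamma_n^{-3}$. With \eqref{short}, this shows that $t_n'/t_n''\to0$. By Lemma~\ref{lem:ren}(4) and (c), the orbit spends a proportion at least
\[
1-\frac5{\lambda_n}-\sum_{j<n}\frac4{\lambda_j}>\frac9{10}
\]
of the times $t_n'<t\le t_n''$ in $U_{i_n}$. Take a continuous function $\psi:M\to[0,1]$ equal to $0$ on $U_0$ and to $1$ on $U_1$. For large $n$, the integral of $\psi$ with respect to $\delta^{t_n''}_{x,f}$ is less than $1/5$ if $n$ is even and greater than $4/5$ if $n$ is odd. So $x$ has historic behavior.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
Since $M$ is connected, it has a Morse function $V_0$ with exactly one local minimum. After an affine change of $V_0$, the Morse lemma gives a chart $\iota_0:\B_4\to\{V_0\le16\}$ in which $V_0=|z|^2$. Take gradients for a metric that is Euclidean in this chart. Let $W_0=-\varpi_0(V_0)\nabla V_0$, where $\varpi_0\ge0$ is smooth and vanishes exactly on $[0,4]$.

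For small $\eta>0$, the map $F_0=W_0^\eta$ is as $C^\infty$-close to the identity as we wish, and $D_0=\iota_0(\B_3)$ is an attracting spot of period $1$. Apply Proposition~\ref{prop:main}. For Theorem~\ref{thmB}, first choose $r$ so large that the given neighborhood contains all smooth diffeomorphisms sufficiently $C^r$-close to $F_0$.

Outside $D_0$ we have $\varphi\circ F=\varphi\circ W_0^\eta$. After shrinking $\cN$, Lemma~\ref{lem:funnel} applies on the closure of $M\setminus D_0$. An orbit that never enters $D_0$ ends with an infinite run near a critical point, and such orbits form a null set. Since $\varphi\circ F$ preserves null sets, almost every point of $M$ has historic behavior.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\mathcal B$ be a Borel set containing all totally historic smooth diffeomorphisms, and let $\mathbb P$ be a Borel probability measure on $\Diff^\infty(M)$. Take an open $\cN$ as in Theorem~\ref{thmB}. Countably many sets $\psi\cN$ cover the group, and $\mathbb P$ is inner regular. So $\mathbb P(\psi\cK)>0$ for some $\psi$ and some compact $\cK\subset\cN$. Theorem~\ref{thmB} gives $F$ with $\cK F\subset\mathcal B$. Hence $\mathbb P(\psi\mathcal BF^{-1})>0$.
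\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
A \emph{periodic spot} is a non-empty open set of periodic points of the same period. Turaev \cite[Section 2]{Tu} proved that diffeomorphisms with a periodic spot are $C^r$-dense in the absolute Newhouse domain, for every finite $r\ge2$. They may be taken smooth: approximate such a map by a smooth one, and then compose with a cutoff of the inverse of the new return map, which is $C^r$-close to the identity. So some $f_*\in\cU$ has a periodic spot.

Choose a disc $\iota_0(\B_4)$ in the spot and an integer $Q_0$ such that $f_*^{Q_0}$ is the identity on the disc and its iterates of orders $0,\dots,Q_0-1$ are disjoint. Let $F_0$ be $f_*$ composed on the right with the flow, for a short time, of an inward radial field on this disc which vanishes on $\B_2$ and near $\partial\B_4$ and is non-zero for $5/2\le|z|\le3$. Then $F_0\in\cU$ has an attracting spot.

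Choose neighborhoods $\cU'$ of $F_0$ and $\cN'$ of the identity in $\Diff^\infty(M)$ with $\cN'\cU'\subset\cU$. By Proposition~\ref{prop:main}(2) with $r$ large, there is a neighborhood $\cN\subset\cN'$ of the identity such that every compact $\cK\subset\cN$ has a translate $\cK F$, with $F\in\cU'$, inside the set described in the theorem. The proof of Corollary~\ref{cor} shows that this set is not shy.
\end{proof}

\end{document}
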